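\documentclass[11pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{enumitem} \setlist{nosep}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}

\newcommand*{\C}{\mathcal{C}}
\newcommand*{\s}{\mathfrak{S}}
\newcommand*{\nest}{\sqsubseteq}
\newcommand*{\pnest}{\sqsubset}
\newcommand*{\trans}{\pitchfork}
\newcommand*{\sees}{\rightsquigarrow}
\newcommand*{\ssm}{\smallsetminus}
\DeclareMathOperator{\dist}{\mathsf{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\mcg}{MCG}
\DeclareMathOperator{\rel}{Rel}

\begin{document}
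\title[Locally finite cubulations up to quasiisometry]{Hierarchically hyperbolic groups are quasiisometric to locally finite cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every hierarchically hyperbolic group, colourable or not, is quasimedian quasiisometric to a uniformly locally finite CAT(0) cube complex. This answers a question of Petyt, and is new for mapping class groups. The cube complex embeds isometrically in a right-angled Artin group, so these groups quasiisometrically embed in finite products of binary trees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction} \label{sec:intro}

Mapping class groups and many cubical groups can be studied within a single framework, that of \emph{hierarchical hyperbolicity} \cite{MM00,BHS19}. One of its main themes is that hierarchically hyperbolic spaces resemble CAT(0) cube complexes. Petyt made this resemblance global by proving that mapping class groups, and more generally \emph{colourable} hierarchically hyperbolic groups, are quasiisometric to finite-dimensional CAT(0) cube complexes \cite{Pet21}. His quasiisometries are \emph{quasimedian}: they take the coarse median of the group to the cubical median, up to a bounded error.

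That theorem has two limitations. First, it needs the domains of the hierarchy to be equivariantly partitioned into finitely many families of pairwise transverse elements. Mapping class groups have such a partition by work of Bestvina--Bromberg--Fujiwara \cite{BBF15}, but Hagen has found a hierarchically hyperbolic group with no colourable structure \cite{Hag23}. Second, the cube complexes are cut out of products of locally infinite trees, and there is no control on their vertex degrees. Petyt asks whether they can be made uniformly locally finite, either for mapping class groups or for all colourable groups \cite[\S1]{Pet21}. For hyperbolic groups this is possible by a theorem of Haglund--Wise \cite{HW12}.

We remove both limitations. No group action is needed.

\begin{mthm} \label{mthm:main}
Let $X$ be a hierarchically hyperbolic space of bounded geometry, for example a mapping class group or any other hierarchically hyperbolic group. There is a uniformly locally finite CAT(0) cube complex $Q$ and a quasimedian quasiisometry $X\to Q$.

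Moreover, the 1--skeleton of $Q$ embeds isometrically in the standard Cayley graph of a finitely generated right-angled Artin group.
\end{mthm}

Any space quasiisometric to a uniformly locally finite complex has bounded geometry, so the hypothesis cannot be weakened. The second statement is not a formal consequence of the first. Indeed, a finitely generated right-angled Artin group embeds isometrically in a finite product of trees, whereas Chepoi--Hagen \cite{CH13} and Davies--Petyt \cite{DP26} have constructed uniformly locally finite CAT(0) cube complexes that do not.

\medskip

Buyalo--Dranishnikov--Schroeder proved that hyperbolic groups quasiisometrically embed in finite products of binary trees \cite{BDS07}. The same holds for right-angled Artin groups by work of Rull \cite{Rul08}, and for groups hyperbolic relative to virtually abelian subgroups by work of Nairne \cite{Nai24}. The known embeddings of mapping class groups use trees or quasitrees of infinite valence \cite{Hum17,BBF21}. Nairne raises the problem of replacing these by binary trees, and asks whether there is even a \emph{regular} map (a Lipschitz map with fibres of bounded cardinality) from a mapping class group to a product of binary trees \cite[Qn~1.9]{Nai24}. Theorem~\ref{mthm:main} and Rull's theorem together settle both problems.

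\begin{mthm} \label{mthm:binary}
Every hierarchically hyperbolic space of bounded geometry, and in particular every mapping class group, quasiisometrically embeds in a finite product of binary trees.
\end{mthm}

Since finite products of trees have finite Assouad--Nagata dimension \cite{LS05}, so do all hierarchically hyperbolic groups. Finiteness of their asymptotic dimension is due to Behrstock--Hagen--Sisto \cite{BHS17}. Durham--Minsky--Sisto obtained finite Assouad--Nagata dimension in the colourable case, and asked about proper, uniformly discrete hierarchically hyperbolic spaces in general \cite[Prop.~6.2, Qn~6.3]{DMS25}. Theorem~\ref{mthm:binary} answers their question for spaces of bounded geometry.

One might expect to prove Theorem~\ref{mthm:main} by first finding a quasimedian version of Theorem~\ref{mthm:binary}; an approach through binary trees is discussed in \cite[\S1]{Pet21}. However, no such version exists, so the right-angled Artin group in Theorem~\ref{mthm:main} cannot be replaced by a product of finite-rank free groups.

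\begin{mthm} \label{mthm:no}
Let $\Sigma$ be an orientable surface of genus $g$ with $p$ marked points, where $3g-3+p\ge2$. With its standard coarse median, $\mcg(\Sigma)$ has no quasimedian quasiisometric embedding in a finite product of trees of bounded valence.
\end{mthm}

Colourability is dealt with by showing that a non-equivariant form of it always holds.

\begin{mthm} \label{mthm:colour}
Let $(X,\s)$ be a hierarchically hyperbolic space of bounded geometry. There is a constant $T$ such that $\{U\in\s:\diam\pi_U(X)>T\}$ can be partitioned into finitely many sets of pairwise transverse domains.
\end{mthm}

By the examples of \cite{CH13,DP26}, the corresponding statement for hyperplanes of uniformly locally finite cube complexes is false. The proof therefore has to use the hierarchy, which leaves the following open.

\begin{question*}
Is every finite-rank, quasigeodesic coarse median space of bounded geometry quasimedian quasiisometric to a uniformly locally finite CAT(0) cube complex?
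\end{question*}

\subsubsection*{\emph{\textbf{Outline of the proof of Theorem~\ref{mthm:main}}}} ~

Section~\ref{sec:colour} proves Theorem~\ref{mthm:colour}. With each domain $U$ we associate two sets $A(U)$ and $O(U)$ of boundedly many domains, in such a way that $A(U)$ meets $O(V)$ whenever $U\bot V$. These sets let us turn a colouring of the orthogonality graph with $m$ colours into one with about $\log m$ colours, and iterating gives an absolute bound. The compression step is modelled on the colour-reduction algorithms of Cole--Vishkin and Linial \cite{CV86,Lin92}.

In Section~\ref{sec:cube} we build $Q$ from walls in $X$, rather than by embedding $X$ in a product of projection complexes as in \cite{HP22,Pet21}. (For a different use of walls in hierarchically hyperbolic spaces, see \cite{PZ24}.) Each wall comes from a \emph{ruler}, which measures progress along a short geodesic in one of the hyperbolic spaces of the hierarchy. Rulers are a version of the thick segments of \cite{BBF21}, and the functions they define are close relatives of the contractions of \cite{HHP23}. We colour the rulers, and then adjust each wall so that it stays clear of later rulers of the same colour. This adjustment is adapted from the construction of nested covers in \cite{BDS07}. Afterwards, any point of $X$ lies in the hulls of both sides of at most one wall of each colour. Together with the coarse Helly property of Haettel--Hoda--Petyt \cite{HHP23}, this gives the first statement of Theorem~\ref{mthm:main}.

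In Section~\ref{sec:raag} we show that the walls contain no long staircase patterns. This allows us to label the hyperplanes of $Q$ by generators of a right-angled Artin group, in the spirit of special cube complexes \cite{HW08} and trace labellings of event structures \cite{CC19}. Theorems~\ref{mthm:binary} and~\ref{mthm:no} are proved in Section~\ref{sec:trees}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Hierarchy structure and notation} \label{subsec:hhs}

A quasigeodesic space has \emph{bounded geometry} if there is some $r_0$ such that, for each $r$, the $r_0$--separated subsets of balls of radius $r$ have bounded cardinality. Equivalently, it is quasiisometric to a connected graph of bounded degree. Hierarchically hyperbolic structures pull back along quasiisometries \cite[Prop.~1.10]{BHS19}. We therefore assume throughout that $X$ is the vertex set of a connected graph of bounded degree, and we fix a basepoint $o\in X$.

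We refer to \cite[Def.~1.1]{BHS19} for the definition of a hierarchically hyperbolic space $(X,\s)$, and list here everything that we use. Each \emph{domain} $U\in\s$ has a geodesic space $\C U$ and a projection $\pi_U:X\to\C U$. Two distinct domains are related in exactly one of the following ways: one is properly nested in the other ($\pnest$), they are orthogonal ($\bot$), or they are transverse ($\trans$). No domain is orthogonal to itself. Nesting, $\nest$, is a partial order with a greatest element, and if $V\nest W$ and $W\bot U$, then $V\bot U$.

Write $U\sees W$ if $U\pnest W$ or $U\trans W$. Thus $U\sees W$ holds exactly when $W$ is neither nested in nor orthogonal to $U$, and so
\begin{equation} \label{eq:up}
U\sees W \text{ and } W\nest Z \quad\Longrightarrow\quad U\sees Z.
\end{equation}
When $U\sees W$, there is a specified point $\rho^U_W\in\C W$. (The $\pi_U(x)$ and $\rho^U_W$ are usually taken to be uniformly bounded sets, and we have chosen a point in each.) We suppress $\pi_U$ when working in $\C U$, writing $\dist_U(x,y)$ for $\dist_{\C U}(\pi_U(x),\pi_U(y))$, for instance. The Gromov product is denoted $(a|b)_c$.

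There is a constant $E\ge1$ for which (H1)--(H10) below hold.
\begin{enumerate}[label=(H\arabic*)]
\item \label{h:hyp} Each $\pi_U$ is $E$--Lipschitz. Geodesic triangles in $\C U$ are $E$--slim, and $(a|c)_w\ge\min\{(a|b)_w,(b|c)_w\}-E$ for all $a,b,c,w\in\C U$.
\item \label{h:finite} Every $\nest$--chain and every set of pairwise orthogonal domains has at most $E$ elements.
\item \label{h:behr} If $U\trans V$, then $\min\{\dist_U(x,\rho^V_U),\dist_V(x,\rho^U_V)\}\le E$ for all $x\in X$.
\item \label{h:rho} If $U\sees W$ and $V\sees W$, and either $U\nest V$ or $U\bot V$, then $\dist_W(\rho^U_W,\rho^V_W)\le E$.
\item \label{h:bgi} If $V\pnest U$ and $\dist_V(x,y)>E$, then $\rho^V_U$ is $E$--close to every geodesic in $\C U$ from $x$ to $y$.
\item \label{h:links} Given $W$, $x$, and $y$, there are at most $E\dist_W(x,y)+E$ domains $T_i\pnest W$ such that every $V\pnest W$ with $\dist_V(x,y)>E$ is nested in some $T_i$.
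\item \label{h:unique} For each $K$ there is some $R$ such that if $\dist_U(x,y)\le K$ for all $U$, then $\dist(x,y)<R$.
\item \label{h:prod} Given $U$, $x$, and $y$, there is a point $\langle x,y\rangle_U\in X$ whose projection to $\C W$ is $E$--close to $x$ if $W\nest U$, to $y$ if $W\bot U$, and to $\rho^U_W$ if $U\sees W$.
\end{enumerate}
Items \ref{h:hyp}--\ref{h:unique} are axioms or immediate consequences of them: see \cite[Lem.~2.1]{BHS19} for \ref{h:finite}, and use partial realisation for the orthogonal case of \ref{h:rho}. Item \ref{h:prod} is the construction of standard product regions \cite[Constr.~5.10]{BHS19}. We write $p_U=\langle o,o\rangle_U$. The \emph{level} of $U$ is the maximal cardinality of a $\nest$--chain with greatest element $U$.

For $A\subset X$, let $\hull(A)$ be the set of $x\in X$ such that, for every $U$, the point $\pi_U(x)$ is $E$--close to a geodesic joining two (possibly equal) points of $\pi_U(A)$. Note that $\hull(A)$ contains $A$ and every neighbour of a point of $A$. Let $\mu$ denote the coarse median of $X$.
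\begin{enumerate}[label=(H\arabic*),start=9]
\item \label{h:median} The point $\mu(x_1,x_2,x_3)$ lies in $\hull\{x_i,x_j\}$ whenever $i\ne j$. Any two points of $X$ are joined by a sequence $x_0,\dots,x_n$ with $\dist(x_i,x_{i+1})\le E$ and $x_j\in\hull\{x_i,x_k\}$ for all $i\le j\le k$.
\item \label{h:helly} If $\mathcal A$ is a family of nonempty, pairwise intersecting subsets of $X$, all but finitely many of which contain $o$, then $\bigcap_{A\in\mathcal A}\hull(A)\ne\varnothing$.
\end{enumerate}
The first part of \ref{h:median} holds by the construction of $\mu$ \cite[Thm~7.3]{BHS19}. The second is the existence of hierarchy paths \cite[Thm~4.4]{BHS19}, combined with the Morse lemma.

Item \ref{h:helly} is a form of the coarse Helly property. By \cite[Lem.~6.2]{BHS19}, there is a constant $\theta$ such that the sets $H_\theta(A)$, defined like $\hull(A)$ but with $\theta$ in place of $E$, are uniformly hierarchically quasiconvex. By \cite[Thm~3.5]{HHP23}, there is then a constant $r$ such that, for any finite family of such sets that intersect pairwise, some point is $r$--close to all of them. Choose a finite set $F$ meeting every member of $\mathcal A$, and apply this to $H_\theta(F)$ together with finitely many of the $H_\theta(A)$. The $r$--neighbourhood of $H_\theta(F)$ is finite by \ref{h:unique}, so it contains a single point that is $r$--close to every $H_\theta(A)$. This gives \ref{h:helly} after increasing $E$, which does not affect the other items.

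A map $f:X\to Y$ of coarse median spaces is \emph{quasimedian} if the distance from $f\mu(x_1,x_2,x_3)$ to $\mu(fx_1,fx_2,fx_3)$ is bounded independently of the $x_i$.

\subsection{Counting domains}

\begin{lemma} \label{lem:few}
For each $r$ there is some $n$ such that if $\dist(x,y)\le r$, then at most $n$ domains $V$ have $\dist_V(x,y)>E$.
\end{lemma}

\begin{proof}
If each domain of level less than $k$ has at most $n_{k-1}$ such $V$ nested in it, then \ref{h:hyp} and \ref{h:links} show that each domain of level $k$ has at most $1+(E^2r+E)n_{k-1}$. Levels are bounded by \ref{h:finite}.
\end{proof}

Let $\rel(x)=\{Y\in\s:\dist_Y(o,x)\ge10E\}$. The next lemma is a version of the usual ordering of relevant domains.

\begin{lemma} \label{lem:order}
For each $x\in X$ there is a function $t:\rel(x)\to\mathbf N$ such that if $Y\trans Y'$ and $t(Y)\le t(Y')$, then $\dist_{Y'}(o,\rho^Y_{Y'})\le E$ and $\dist_Y(x,\rho^{Y'}_Y)\le E$.
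\end{lemma}

\begin{proof}
Fix an edge-path $(x_i)$ from $o$ to $x$, and let $t(Y)$ be the least $i$ with $\dist_Y(o,x_i)>3E$. Suppose that $Y\trans Y'$ and $\dist_{Y'}(o,\rho^Y_{Y'})\le E$. In $\C Y'$, both $x$ and $x_{t(Y')}$ are more than $E$ away from $\rho^Y_{Y'}$, so by \ref{h:behr} both are $E$--close to $\rho^{Y'}_Y$ in $\C Y$. Hence $\dist_Y(o,x_{t(Y')})\ge8E$, which forces $t(Y)<t(Y')$. By \ref{h:behr} applied to $o$, every transverse pair satisfies our supposition in one of its two orders, and the lemma follows.
\end{proof}

The following is a variant of the passing-up lemmas of \cite[Lem.~2.5]{BHS19} and \cite{Dur23}.

\begin{lemma} \label{lem:crowd}
For each $K$ there is some $n$ with the following property. Let $\mathcal Y\subset\rel(x)$. Suppose that for every domain $Z$, after discarding at most one element of $\mathcal Y$, the set $\{\rho^Y_Z:Y\in\mathcal Y,\ Y\pnest Z\}$ has diameter at most $K$. Then $|\mathcal Y|\le n$.
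\end{lemma}

\begin{proof}
The hypothesis passes to subsets, so by \ref{h:finite} and Ramsey's theorem we may assume that $\mathcal Y$ is finite and pairwise transverse. We show by induction that each domain $Z$ of level at most $k$ has at most $n_k$ elements of $\mathcal Y$ nested in it, where $n_0=0$ and $n_k=4+(E(K+2E)+E)n_{k-1}$.

Omitting $Z$ itself and the discarded element, list the elements of $\mathcal Y$ nested in $Z$ as $Y_1,\dots,Y_m$, with $t(Y_1)\le\dots\le t(Y_m)$. We may assume that $m>2$. Let $q=p_{Y_1}$ and $q'=p_{Y_m}$, so that $\dist_Z(q,q')\le K+2E$. For $1<i<m$, Lemma~\ref{lem:order} shows that $\dist_{Y_i}(o,q)\le2E$ and $\dist_{Y_i}(x,q')\le2E$, whence $\dist_{Y_i}(q,q')\ge6E$. Now \ref{h:links} gives $m-2\le(E(K+2E)+E)n_{k-1}$, as required. To finish, take $Z$ to be the greatest domain.
\end{proof}

\subsection{Walls and colourings} \label{subsec:walls}

A \emph{wall} in $X$ is a partition into two nonempty \emph{sides}. Two walls \emph{cross} if each side of one meets each side of the other. Suppose that we are given a set of walls, only finitely many of which separate any two given points. An \emph{orientation} is a choice of one side of each wall such that the chosen sides intersect pairwise. Each $x\in X$ determines an orientation $\Phi(x)$. The orientations that differ from $\Phi(o)$ on finitely many walls are the vertices of the \emph{dual} CAT(0) cube complex \cite{Sag95,Nic04}. The distance between two vertices in its 1--skeleton is the number of walls on which they differ, and the median is given by majority vote. We always use this metric on cube complexes.

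By the de Bruijn--Erd\H os theorem, a graph is $k$--colourable if all of its finite subgraphs are. In particular, a directed graph without loops whose out-degrees are at most $d$ has a proper colouring with $2d+1$ colours, because each of its finite subgraphs has a vertex of degree at most $2d$.

\section{Colouring the domains} \label{sec:colour}

Here we prove Theorem~\ref{mthm:colour}. We first give a purely graph-theoretic criterion for finite colourability, and then verify it for the orthogonality relation.

\subsection{Colour reduction}

\begin{proposition} \label{prop:reduction}
Let $G$ be a graph, let $\lambda$ be a function from its vertices to a finite set $\Lambda$, and let $d\ge1$. Suppose that each vertex $u$ is assigned sets $A(u)$ and $O(u)$ of at most $d$ vertices, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $u$ is adjacent to $v$, then $A(u)\cap O(v)\ne\varnothing$.
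\item If $a\in A(u)$ and $b\in O(u)$, then either $a$ is adjacent to $b$ or $\lambda(a)\ne\lambda(b)$.
\end{enumerate}
Then $G$ has finite chromatic number.
\end{proposition}

\begin{proof}
Let $I$ and $J$ be disjoint subsets of an $m$--element set, each of size at most $d$. A uniformly random subset contains $I$ and misses $J$ with probability at least $4^{-d}$, and there are at most $(m+1)^{2d}$ pairs $(I,J)$. By the union bound, there is a family $\mathcal S_m$ of at most $1+2d\,4^d\ln(m+1)$ subsets such that, for every pair $(I,J)$, some member contains $I$ and misses $J$. In particular, $|\mathcal S_m|\le C_0\sqrt m$ for some $C_0=C_0(d)\ge1$.

For a finite nonempty set $F$ of vertices, let $\chi(F)$ be the chromatic number of the subgraph it induces, and let $F^+=F\cup\bigcup_{u\in F}(A(u)\cup O(u))$. Take an optimal colouring of $F^+$ and pair it with $\lambda$. This gives a colouring $c$ of $F^+$ by a set of size $m=|\Lambda|\chi(F^+)$. For $u\in F$, the sets $c(A(u))$ and $c(O(u))$ are disjoint by (ii), so we can choose $\sigma(u)\in\mathcal S_m$ containing the first and missing the second. If $u,v\in F$ are adjacent and $w\in A(u)\cap O(v)$, then $c(w)\in\sigma(u)\ssm\sigma(v)$. Thus $\sigma$ is a proper colouring of $F$, and
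\[
\chi(F)\le C\sqrt{\chi(F^+)}, \qquad\text{where } C=C_0\sqrt{|\Lambda|}.
\]
Since $|F^+|\le(2d+1)|F|$, applying this $n$ times gives $\chi(F)\le C^2\big((2d+1)^n|F|\big)^{2^{-n}}$. Letting $n\to\infty$, we find that $\chi(F)\le C^2$ for every finite $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:colour}}

Call a domain $W$ \emph{wide} if $\dist_W(o,x)>10E$ for some $x\in X$. For each wide $W$, choose an edge-path from $o$ to such a point $x$. Let $x_W$ be the first vertex of this path for which some $Y\nest W$ has $\dist_Y(o,x_W)>10E$, and let $\phi(W)$ be one such $Y$. Then $\phi(W)$ is wide, and
\begin{equation} \label{eq:phi}
\dist_Z(o,x_W)\le11E \text{ for all } Z\nest W, \qquad \dist_W(o,\rho^{\phi(W)}_W)\le12E \text{ if } \phi(W)\ne W.
\end{equation}
The second inequality follows from the first and \ref{h:bgi}.

\begin{definition}[Ancestor]
A domain $W$ is an \emph{ancestor} of $U$ if $U\sees W$,
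\[
\dist_W(o,\rho^U_W)\ge20E, \qquad\text{and}\qquad \dist_Z(\rho^W_Z,\rho^U_Z)\le30E \text{ whenever } W\pnest Z.
\]
It is a \emph{weak ancestor} if the same holds with $19E$ and $31E$ in place of $20E$ and $30E$.
\end{definition}

The points $\rho^U_Z$ are defined by \eqref{eq:up}. Weak ancestors of $U$ are wide and lie in $\rel(p_U)$, so their number is bounded independently of $U$, by Lemma~\ref{lem:crowd} with $K=62E$.

Let $R_0$ be given by \ref{h:unique} for $K=32E$. For wide $U$, define
\begin{align*}
A(U) &= \{\phi(W) : W=U \text{ or } W \text{ is an ancestor of } U\}, \\
O(U) &= \{Y \text{ wide} : Y\bot U, \text{ and } \dist_Y(p_U,y)>E \text{ for some } y \text{ with } \dist(p_U,y)\le R_0\}.
\end{align*}
The sets $A(U)$ have uniformly bounded cardinality. So do the sets $O(U)$, by Lemma~\ref{lem:few} and the fact that $X$ has bounded degree.

\begin{lemma} \label{lem:meet}
If $U$ and $V$ are wide and $U\bot V$, then $A(U)\cap O(V)\ne\varnothing$.
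\end{lemma}

\begin{proof}
Say that a domain $W\bot V$ is \emph{initial} if $\dist_Z(o,\rho^W_Z)\le30E$ for every $Z$ with $Z\bot V$ and $W\sees Z$. We shall twice use the following observation. If $W\bot V$ and $W\sees Z$, then $Z$ is not nested in $V$, so either $Z\bot V$ or $V\sees Z$.

\smallskip\noindent\emph{Step 1: if $W$ is wide and initial, then $\phi(W)\in O(V)$.}
Let $y=\langle x_W,p_V\rangle_W$. We bound $\dist_Z(y,p_V)$ for every $Z$, recalling that $\dist_Z(o,p_V)\le E$ when $Z\bot V$.
\begin{itemize}
\item If $Z\nest W$, then $Z\bot V$, and the distance is at most $13E$ by \eqref{eq:phi}.
\item If $Z\bot W$, then it is at most $E$.
\item If $W\sees Z$ and $Z\bot V$, then it is at most $32E$, because $W$ is initial.
\item If $W\sees Z$ and $V\sees Z$, then it is at most $3E$, by \ref{h:rho}.
\end{itemize}
Hence $\dist(y,p_V)\le R_0$. As $\phi(W)\bot V$ and $\dist_{\phi(W)}(y,p_V)>8E$, we have $\phi(W)\in O(V)$.

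\smallskip\noindent\emph{Step 2: either $U$ or one of its ancestors is initial.}
Consider
\[
\mathcal Z=\{Z : Z\bot V,\ U\sees Z,\ \dist_Z(o,\rho^U_Z)\ge20E\}\subset\rel(p_U).
\]
If $\mathcal Z$ is empty then $U$ is initial. Otherwise, let $t$ be the function of Lemma~\ref{lem:order} for $p_U$, and choose $W$ to minimise $t$ among the $\nest$--maximal elements of $\mathcal Z$. Note that $\dist_W(o,p_U)\ge19E$.

Suppose that $W\pnest Z$. If $V\sees Z$, then $\rho^W_Z$ and $\rho^U_Z$ are both $E$--close to $\rho^V_Z$, by \ref{h:rho}. If $Z\bot V$, then maximality of $W$ gives $\dist_Z(o,\rho^U_Z)<20E$, so $\dist_Z(o,p_U)<21E$. By \ref{h:bgi}, the point $\rho^W_Z$ is $E$--close to a geodesic from $o$ to $p_U$. Therefore
\begin{equation} \label{eq:above}
\dist_Z(o,\rho^W_Z)\le22E \quad\text{and}\quad \dist_Z(\rho^W_Z,\rho^U_Z)\le23E \qquad\text{if } W\pnest Z \text{ and } Z\bot V.
\end{equation}
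This shows that $W$ is an ancestor of $U$.

Suppose that $W$ is not initial, so that some $Z\bot V$ has $W\sees Z$ and $\dist_Z(o,\rho^W_Z)>30E$. By \eqref{eq:above}, we have $Z\trans W$. Applying \ref{h:behr} to $o$ gives $\dist_W(o,\rho^Z_W)\le E$. Thus $\dist_W(p_U,\rho^Z_W)\ge18E$, and applying \ref{h:behr} to $p_U$ gives $\dist_Z(p_U,\rho^W_Z)\le E$. Hence $\dist_Z(o,p_U)>29E$. By the definition of $p_U$, this implies that $U\sees Z$ and $Z\in\mathcal Z$.

Let $Z'$ be a maximal element of $\mathcal Z$ with $Z\nest Z'$. Since $Z\trans W$, the domain $Z'$ is neither equal nor orthogonal to $W$. Both are maximal, so $Z'\trans W$. By \ref{h:rho} we have $\dist_W(o,\rho^{Z'}_W)\le2E$. But $t(W)\le t(Z')$, so Lemma~\ref{lem:order} gives $\dist_W(p_U,\rho^{Z'}_W)\le E$. This contradicts $\dist_W(o,p_U)\ge19E$, so $W$ is initial.
\end{proof}

\begin{lemma} \label{lem:apart}
If $Y\in A(U)$ and $Y'\in O(U)$, then $Y\ne Y'$. Moreover, either $Y\bot Y'$, or $Y=\phi(W)$ for some weak ancestor $W$ of $Y'$.
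\end{lemma}

\begin{proof}
Write $Y=\phi(W)$. If $W=U$, then $Y\nest U$ and $U\bot Y'$, so $Y\bot Y'$ and we are done. Suppose instead that $W$ is an ancestor of $U$. Then $Y$ is not orthogonal to $U$. This is clear if $Y=W$, and otherwise orthogonality would give $\dist_W(o,\rho^U_W)\le13E$, by \ref{h:rho} and \eqref{eq:phi}. In particular, $Y\ne Y'$.

If $W\bot Y'$, then $Y\bot Y'$. We cannot have $W\nest Y'$, because $W$ is not orthogonal to $U$. The remaining case is that $Y'\sees W$. Then \eqref{eq:up} and \ref{h:rho} show that $\rho^{Y'}_Z$ is defined and $E$--close to $\rho^U_Z$ whenever $W\nest Z$. Hence $W$ is a weak ancestor of $Y'$.
\end{proof}

\begin{theorem} \label{thm:colour}
The wide domains can be partitioned into finitely many sets of pairwise transverse domains.
\end{theorem}

\begin{proof}
For each wide $Y'$ and each weak ancestor $W$ of $Y'$ with $\phi(W)\ne Y'$, draw an arrow from $Y'$ to $\phi(W)$. The resulting directed graph has bounded out-degree, so it has a finite proper colouring $\lambda$. By Lemmas~\ref{lem:meet} and~\ref{lem:apart}, Proposition~\ref{prop:reduction} applies to the graph whose vertices are the wide domains and whose edges are the orthogonal pairs. Take a finite proper colouring of that graph, and refine it by level. Distinct domains of the same colour are then neither orthogonal nor nested.
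\end{proof}

Theorem~\ref{mthm:colour} follows, with $T=20E$.

\section{Construction of the cube complex} \label{sec:cube}

In this section we prove the first statement of Theorem~\ref{mthm:main}. Set $L=100E$.

\subsection{Rulers}

\begin{definition}[Ruler]
A \emph{ruler} on a domain $U$ is a pair $g=(U,z)$, where $z=z_g\in X$ satisfies the following.
\begin{enumerate}[label=(R\arabic*)]
\item \label{r:far} $\dist_U(o,z)\ge2L$.
\item \label{r:slice} $\dist_W(z,o)\le E$ whenever $W\bot U$, and $\dist_W(z,\rho^U_W)\le E$ whenever $U\sees W$.
\item \label{r:thick} $\dist_V(o,z)\le21L$ for every $V\pnest U$ with $\dist_U(z,\rho^V_U)\le4L$.
\end{enumerate}
We also write $g$ for the 1--Lipschitz function on $\C U$ given by
\[
g(w)\;=\;\max\{0,\,L-(o|w)_z\}\;=\;\max\{0,\,(z|w)_o-\dist_U(o,z)+L\},
\]
and for the $E$--Lipschitz function $g\pi_U$ on $X$.
\end{definition}

Thus $g$ records how far a geodesic from $o$ to $w$ follows the last $L$ units of a geodesic from $o$ to $z$. We have $g(o)=0$ and $g(z)=L$. If $g(x)>0$, then $\dist_U(o,x)\ge(z|x)_o>L$. In particular, $U$ is wide.

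\begin{lemma} \label{lem:ruler}
Let $g=(U,z)$ be a ruler.
\begin{enumerate}[label=(\alph*)]
\item If $w\in\C U$ is $s$--close to a geodesic from $w_1$ to $w_2$, then
\[ \min\{g(w_1),g(w_2)\}-s-E\le g(w)\le\max\{g(w_1),g(w_2)\}+s+E. \]
\item If $x\in\hull(A)$, then $\inf_Ag-2E\le g(x)\le\sup_Ag+2E$.
\item If $h$ is a ruler on a domain $V\trans U$, then one of $g$ and $h$ varies by at most $2E$ on the subset of $X$ where the other is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that $s=0$, and it suffices to consider the function $F(w)=(z|w)_o$. Since $(w_1|w_2)_w=0$, there is some $i$ with $(w_i|z)_w\le E$. That is, $\dist_U(z,w_i)\ge\dist_U(z,w)+\dist_U(w,w_i)-2E$. As $\dist_U(o,w_i)\le\dist_U(o,w)+\dist_U(w,w_i)$, we get $F(w_i)\le F(w)+E$, which is the lower bound. Exchanging $o$ and $z$ replaces $F$ by $\dist_U(o,z)-F$, and yields the upper bound. Item (b) follows from (a).

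For (c), by \ref{h:behr} and symmetry we may assume that $\dist_V(o,\rho^U_V)\le E$. If $h(x)>0$, then $\dist_V(x,\rho^U_V)>L-E$, so $\dist_U(x,\rho^V_U)\le E$. Hence $g(x)$ is within $E$ of $g(\rho^V_U)$.
\end{proof}

Condition \ref{r:thick} is weak enough for rulers to detect the metric of $X$.

\begin{lemma} \label{lem:enough}
There is a constant $R$ such that if $\dist(x,y)\ge R$, then, perhaps after exchanging $x$ and $y$, some ruler $g$ has $g(x)\ge99E$ and $g(y)=0$.
\end{lemma}

\begin{proof}
By \ref{h:unique}, if $R$ is large then some domain $U$ has $\dist_U(x,y)\ge20L$. Choose $U$ to be $\nest$--minimal with this property. In $\C U$ we have $(o|y)_x+(o|x)_y=\dist_U(x,y)$, so we may assume that $(o|y)_x\ge10L$. Every geodesic from $o$ to $y$ is then at distance at least $10L$ from $x$.

Let $z=\langle x,o\rangle_U$, which satisfies \ref{r:far} and \ref{r:slice}. If $V\pnest U$ and $\dist_U(z,\rho^V_U)\le4L$, then $\dist_V(o,y)\le E$ by \ref{h:bgi}. Also $\dist_V(y,x)<20L$ by minimality, and $\dist_V(x,z)\le E$. This gives \ref{r:thick}, so $g=(U,z)$ is a ruler. Finally, $g(x)\ge g(z)-E=99E$, and $g(y)=0$ because $(o|y)_z\ge10L-E$.
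\end{proof}

It is also strong enough for them to be coloured.

\begin{lemma} \label{lem:ruler_colour}
There is a colouring of the rulers with finitely many colours, and a total order $<$ on the rulers, such that if $g<h$ have the same colour, then $g$ varies by at most $2E$ on $\{x\in X:h(x)>3E\}$.
\end{lemma}

\begin{proof}
Call two distinct rulers $(U,z)$ and $(U,z')$ on the same domain \emph{close} if $\dist_U(z,z')\le3L$. We claim that in this case $\dist_W(z,z')\le42L$ for all $W$. For $W$ not nested in $U$, this follows from \ref{r:slice}. If $W\pnest U$ and $\dist_W(z,z')>E$, then $\rho^W_U$ is $4L$--close to both $z$ and $z'$ by \ref{h:bgi}, so \ref{r:thick} applies to both. By the claim and \ref{h:unique}, the distance $\dist(z,z')$ is uniformly bounded. Since $X$ has bounded degree, each ruler is close to boundedly many others. Combining this with Theorem~\ref{thm:colour}, we can colour the rulers with finitely many colours so that distinct rulers of the same colour either are on transverse domains, or are on the same domain and are not close.

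Let $g$ and $h$ be distinct rulers of the same colour. We show that one of them varies by at most $2E$ on the set where the other is positive. For transverse domains this is Lemma~\ref{lem:ruler}(c). Otherwise, we may write $g=(U,z)$ and $h=(U,z')$, with $\dist_U(o,z)\le\dist_U(o,z')$. As they are not close, $(z|z')_o<\dist_U(o,z')-\frac32L$. If $h(x)>0$, then $(z'|x)_o>\dist_U(o,z')-L>(z|z')_o+E$. Two applications of the inequality in \ref{h:hyp} now give $|(z|x)_o-(z|z')_o|\le E$. So $g$ varies by at most $2E$ on $\{h>0\}$.

Let $\nu(g)\ge1$ be the distance in $X$ from $o$ to $\{g>0\}$, and choose any total order such that $g<h$ implies $\nu(g)\le\nu(h)$. Suppose that $g<h$ have the same colour. If $g$ varies by at most $2E$ on $\{h>0\}$ then we are done, so suppose that $h$ varies by at most $2E$ on $\{g>0\}$. A point of $\{g>0\}$ nearest to $o$ has a neighbour at which $h$ vanishes. Hence $h\le3E$ on $\{g>0\}$. In other words, $g$ vanishes on $\{h>3E\}$.
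\end{proof}

Fix such a colouring and order, and let $N$ be the number of colours.

\subsection{From rulers to walls}

The obvious wall to associate with a ruler $g$ is the one with side $\{g\ge50E\}$. However, a single edge of $X$ may be cut by many of these walls, so they need to be modified.

For a ruler $h$, let $B_h=\{x\in X:h(x)\ge20E\}$. Given $g$, consider the intersection graph of the sets $B_h$, where $h$ ranges over the rulers with $h>g$ that have the same colour as $g$. A \emph{$g$--cluster} is the union of the sets in one connected component of this graph. Define $H_g$ to be the union of $\{g\ge50E\}$ with all the $g$--clusters that meet $\{g\ge50E\}$.

\begin{lemma} \label{lem:walls}
For every ruler $g$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\{g\ge50E\}\subset H_g\subset\{g\ge48E\}$.
\item If $h>g$ has the same colour as $g$, then $B_h$ is contained in $H_g$ or in $X\ssm H_g$.
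\end{enumerate}
\end{lemma}

\begin{proof}
Item (b) holds because $B_h$ lies in a $g$--cluster, and distinct $g$--clusters are disjoint.

For (a), let $\mathcal F$ be a finite set of rulers of one colour such that the sets $B_f$, for $f\in\mathcal F$, have connected intersection graph. We claim that their union lies in $\{h\ge18E\}$, where $h=\min\mathcal F$. Indeed, by induction on $|\mathcal F|$, the union of the sets in any one component of $\mathcal F\ssm\{h\}$ lies in $\{h'\ge18E\}$ for some $h'>h$ in $\mathcal F$. By Lemma~\ref{lem:ruler_colour}, the function $h$ varies by at most $2E$ on that union. The union meets $B_h$, and the claim follows.

Any two points of a $g$--cluster lie in the union of such a finite family, and hence in $\{h\ge18E\}$ for some $h>g$ of the same colour as $g$. So $g$ varies by at most $2E$ on each $g$--cluster, which proves (a).
\end{proof}

Since $z_g\in H_g$ and $o\notin H_g$, the pair $\{H_g,X\ssm H_g\}$ is a wall. Let $\mathcal W$ be the set of all walls obtained in this way. For each wall in $\mathcal W$, choose one ruler that defines it, and identify the wall with that ruler. As $H_h\subset B_h$, Lemma~\ref{lem:walls}(b) shows that walls of the same colour do not cross.

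Say that a wall $g$ is \emph{undecided} at $x\in X$ if $x\in\hull(H_g)\cap\hull(X\ssm H_g)$. The next statement is the purpose of the construction.

\begin{proposition} \label{prop:undecided}
At most $N$ walls are undecided at any one point of $X$.
\end{proposition}

\begin{proof}
Suppose that $g<h$ have the same colour and are both undecided at $x$. Since $x\in\hull(H_h)$, Lemmas~\ref{lem:ruler}(b) and~\ref{lem:walls}(a) give $h(x)\ge46E$. By Lemma~\ref{lem:walls}(b), one side of $g$ is disjoint from $B_h$. The point $x$ lies in the hull of that side, so $h(x)\le22E$. This is a contradiction.
\end{proof}

\subsection{The dual cube complex}

If a wall separates $x$ from one of its neighbours, then it is undecided at $x$. Hence any two points $x$ and $y$ are separated by at most $N\dist(x,y)$ walls. We can therefore form the CAT(0) cube complex $Q$ dual to $\mathcal W$, and the map $\Phi:X\to Q$ of Section~\ref{subsec:walls} is $N$--Lipschitz.

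\begin{theorem} \label{thm:cube}
The complex $Q$ is uniformly locally finite, and $\Phi$ is a quasimedian quasiisometry.
\end{theorem}

\begin{proof}
\emph{Lower bound on distances.}
Join $x$ to $y$ by a sequence as in \ref{h:median}, and let $R$ be as in Lemma~\ref{lem:enough}. Proceeding greedily along the sequence, choose terms $x=y_0,y_1,\dots,y_n$, in this order, with $R\le\dist(y_i,y_{i+1})\le R+E$ and $\dist(y_n,y)<R$. For each $i<n$, Lemma~\ref{lem:enough} gives a ruler $g_i$ that is $0$ at one of $y_i$ and $y_{i+1}$, and at least $99E$ at the other.

Suppose that $g_i(y_i)=0$; the other case is symmetric. If $w$ is a term of the sequence preceding $y_i$, then $y_i\in\hull\{w,y_{i+1}\}$, so $g_i(w)\le2E$ by Lemma~\ref{lem:ruler}(b). If $w$ follows $y_{i+1}$, then $y_{i+1}\in\hull\{y_i,w\}$, so $g_i(w)\ge97E$. By Lemma~\ref{lem:walls}(a), the wall defined by $g_i$ separates the terms up to $y_i$ from the terms from $y_{i+1}$ onwards. These $n$ walls are thus distinct, and all of them separate $x$ from $y$. Hence
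\begin{equation} \label{eq:lower}
\dist_Q(\Phi(x),\Phi(y))\;\ge\; n\;\ge\;\frac{\dist(x,y)}{R+E}-1.
\end{equation}

\emph{Medians.}
Let $m=\mu(x_1,x_2,x_3)$. If $\Phi(m)$ differs from the median of the $\Phi(x_i)$ on a wall $g$, then $g$ separates $m$ from two of the $x_i$. By \ref{h:median}, the wall $g$ is undecided at $m$. Proposition~\ref{prop:undecided} shows that $\Phi$ is quasimedian, with error at most $N$.

\emph{Coarse surjectivity.}
Let $v$ be a vertex of $Q$. The sides chosen by $v$ intersect pairwise, and all but finitely many contain $o$. By \ref{h:helly}, some point $\xi(v)\in X$ lies in all of their hulls. Every wall on which $v$ and $\Phi(\xi(v))$ differ is then undecided at $\xi(v)$, so $\dist_Q(v,\Phi(\xi(v)))\le N$. Together with \eqref{eq:lower}, this shows that $\Phi$ is a quasiisometry.

\emph{Local finiteness.}
A vertex $v$ is determined by $\xi(v)$ and a subset of the walls undecided at $\xi(v)$, so the fibres of $\xi$ have at most $2^N$ elements. If $v'$ is adjacent to $v$, then $\dist_Q(\Phi(\xi(v)),\Phi(\xi(v')))\le2N+1$, and so $\dist(\xi(v),\xi(v'))\le(2N+2)(R+E)$ by \eqref{eq:lower}. Balls of this radius in $X$ have uniformly bounded cardinality, which bounds the degree of $v$.
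\end{proof}

\section{Embedding in a right-angled Artin group} \label{sec:raag}

We now prove the second statement of Theorem~\ref{mthm:main}, for the complex $Q$ just constructed.

For walls $f$ and $e$, write $f\prec e$ if $H_e\subsetneq H_f$. No $H_e$ contains $o$, so two distinct walls $e$ and $f$ either cross, are $\prec$--comparable, or have $H_e\cap H_f=\varnothing$. The set $D(e)=\{f:f\prec e\}$ is finite, because its elements separate $o$ from $z_e$. Its maximal elements are called the \emph{parents} of $e$.

We identify a vertex of $Q$ with the set of walls $g$ for which it chooses $H_g$. The vertices are then exactly the finite, downward-closed sets $v\subset\mathcal W$ such that the sets $H_g$, for $g\in v$, intersect pairwise. Incomparable elements of a vertex cross.

\subsection{Bounding staircases}

Crossing walls need not come from orthogonal domains. They do if they cross with room to spare.

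\begin{lemma} \label{lem:cross}
Let $g$ and $h$ be rulers on $U$ and $Y$, respectively. Suppose that there are $x,x',y\in X$ with
\[
g(x),h(x)\ge48E, \qquad g(x')\ge48E,\ h(x')<20E, \qquad g(y)<20E,\ h(y)\ge48E.
\]
Then $U\bot Y$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:ruler}(c) rules out $U\trans Y$. Suppose that $Y\pnest U$. The values of $h$ show that $\dist_Y(x,x')>E$ and $\dist_Y(o,y)>E$. By \ref{h:bgi} and Lemma~\ref{lem:ruler}(a), the first gives $g(\rho^Y_U)\ge46E$ and the second gives $g(\rho^Y_U)\le22E$, which is absurd. The case $U\pnest Y$ is symmetric.

Finally, suppose that $U=Y$. On a geodesic in $\C U$ from $x$ to $x'$ there is a point $w$ with $h(w)=34E$, and Lemma~\ref{lem:ruler}(a) gives $g(w)\ge47E$. By slimness, $w$ is $2E$--close to a geodesic from $x'$ to $o$, from $o$ to $y$, or from $y$ to $x$. These cases respectively give $h(w)\le23E$, $g(w)\le23E$, and $h(w)\ge45E$. Each is a contradiction.
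\end{proof}

\begin{proposition} \label{prop:stairs}
There is a number $n_0$ such that, for every wall $h$, at most $n_0$ walls $f\prec h$ are parents of walls that cross $h$.
\end{proposition}

\begin{proof}
By the pigeonhole principle, it suffices to bound $n$ in the following situation: $f_1,\dots,f_n\in D(h)$ are distinct and of one colour, $e_1,\dots,e_n$ cross $h$ and are of one colour, and $f_i$ is a parent of $e_i$. Let $U_i$ be the domain of $e_i$ and $Y_i$ the domain of $f_i$.

The $f_i$ do not cross, and each $H_{f_i}$ contains $H_h$, so we can assume that $f_1\prec\dots\prec f_n$. If $i<j$, then $H_{f_i}$ meets both sides of $f_j$, so Lemma~\ref{lem:walls}(b) rules out $f_j<f_i$. The same lemma then gives
\begin{equation} \label{eq:B}
B_{f_j}\subset H_{f_i} \qquad\text{for } i<j.
\end{equation}
Next, $e_i$ crosses $f_j$ whenever $i<j$. Indeed, $H_{f_j}$ contains $H_h$, so it meets both sides of $e_i$, and $f_j\not\prec e_i$ because $f_i$ is a parent of $e_i$. As $e_j$ does not cross $f_j$, the $e_i$ are distinct. Let $e_k$ be the least of them in the order $<$.

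Suppose that $i\ne k$ and $j\ge i+2$. Choose $x\in H_{e_i}\cap H_h$ and $x'\in H_{e_i}\ssm H_{f_{i+1}}$. By \eqref{eq:B}, we have $f_j(x')<20E$. By Lemma~\ref{lem:walls}(b), one side of $e_k$ is disjoint from $B_{e_i}$. Since $e_k$ crosses $h$, that side contains a point $y\in H_h$, and $e_i(y)<20E$. By Lemma~\ref{lem:walls}(a), the points $x,x',y$ satisfy the hypotheses of Lemma~\ref{lem:cross} for the rulers $e_i$ and $f_j$. Thus $U_i\bot Y_j$.

On the other hand, if $j\le i$, then $z_{e_i}\in H_{e_i}\subset H_{f_j}$, so $\dist_{Y_j}(o,z_{e_i})>L$. By \ref{r:slice}, the domain $Y_j$ is not orthogonal to $U_i$.

Choose a set $I\subset\{1,\dots,n\}\ssm\{k\}$ of at least $\frac{n-1}2$ indices of the same parity. For $i,j\in I$, we have shown that $U_i\bot Y_j$ if and only if $i<j$. In particular, the domains $Y_j$ with $j\in I$ are distinct. They lie in $\rel(z_h)$, because $f_j(z_h)>0$.

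We check the hypothesis of Lemma~\ref{lem:crowd}. Given a domain $Z$, suppose that $i\in I$ is least such that $Y_i\pnest Z$, and that $j\in I$ is another index with $Y_j\pnest Z$. The domain $Z$ is not orthogonal to $U_i$, because $Y_i$ is not. It is not nested in $U_i$, because $Y_j\bot U_i$. So $U_i\sees Z$, and $\rho^{Y_j}_Z$ is $E$--close to $\rho^{U_i}_Z$ by \ref{h:rho}. Discarding $Y_i$, we see that Lemma~\ref{lem:crowd} applies with $K=2E$. This bounds $|I|$, and hence $n$.
\end{proof}

\subsection{Labelling the walls}

Draw an arrow from $h$ to $f$ whenever $f\prec h$ is a parent of a wall that crosses $h$. By Proposition~\ref{prop:stairs}, this directed graph has a finite proper colouring. Let $c$ be its common refinement with the colouring of Section~\ref{sec:cube}. Crossing walls have different values of $c$, and moreover
\begin{equation} \label{eq:star}
\text{if $f$ is a parent of $e$ and $h$ crosses $e$, then } c(f)\ne c(h).
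\end{equation}
Indeed, $H_h$ meets $H_f$ and does not contain it, so either $h$ crosses $f$ or $f\prec h$.

Both $D(e)$ and $D(e)\cup\{e\}$ are vertices of $Q$. By Theorem~\ref{thm:cube}, the fibres of the map $e\mapsto D(e)$ therefore have bounded cardinality. Choose a function $\iota$ from $\mathcal W$ to a finite set that is injective on each fibre, and define the \emph{label} of $e$ to be
\[
\ell(e)=\big(c(e),\ \{c(f):f\text{ is a parent of }e\},\ \iota(e)\big).
\]
Let $\Gamma$ be the finite simplicial graph whose vertices are the labels, with an edge joining $\ell(e)$ to $\ell(h)$ whenever $e$ and $h$ cross.

\begin{lemma} \label{lem:labels}
The labels have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $f$ is a parent of $e$, then $\ell(f)$ and $\ell(e)$ are not adjacent in $\Gamma$.
\item If $v$ is a vertex of $Q$, and $e,e'\notin v$ are distinct walls such that $v\cup\{e\}$ and $v\cup\{e'\}$ are vertices, then $\ell(e)\ne\ell(e')$.
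\end{enumerate}
\end{lemma}

\begin{proof}
For (a), suppose that $f'$ and $e'$ cross, with $\ell(f')=\ell(f)$ and $\ell(e')=\ell(e)$. Then $e'$ has a parent $f''$ with $c(f'')=c(f)=c(f')$, contradicting \eqref{eq:star}.

For (b), if $D(e)=D(e')$ then $\iota(e)\ne\iota(e')$. Otherwise, we may assume that $D(e)\ssm D(e')$ is nonempty. Let $f$ be a maximal element of it. Since $D(e')$ is downward closed, $f$ is a parent of $e$, and in particular $f\in v$. We have $f\not\prec e'$ by choice, and $e'\not\prec f$ because $e'\notin v$. So $f$ and $e'$ are incomparable elements of the vertex $v\cup\{e'\}$, and hence they cross. By \eqref{eq:star}, no parent $f'$ of $e'$ has $c(f')=c(f)$. Thus $\ell(e)$ and $\ell(e')$ differ in their second entries.
\end{proof}

Let $A_\Gamma$ be the right-angled Artin group generated by the vertices of $\Gamma$, with adjacent generators commuting. Recall that a word in the generators that is not geodesic must have a subword $s^{\pm1}ws^{\mp1}$ in which every letter of $w$ is adjacent to $s$ in $\Gamma$ \cite{HM95}.

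\begin{theorem} \label{thm:raag}
The 1--skeleton of $Q$ embeds isometrically in the standard Cayley graph of $A_\Gamma$.
\end{theorem}

\begin{proof}
Given a vertex $v$, list its elements as $e_1,\dots,e_k$ in an order extending $\prec$, and set $\Psi(v)=\ell(e_1)\cdots\ell(e_k)$. Any two such lists are related by a sequence of swaps of consecutive incomparable elements. Such elements cross, so their labels commute, and $\Psi(v)$ is well defined.

Let $u$ and $v$ be vertices, and consider the vertex $m=u\cap v$. Listing the elements of $m$ first, we can write $\Psi(u)=\Psi(m)p$ and $\Psi(v)=\Psi(m)q$, where $p$ and $q$ are the positive words that list the labels of $u\ssm m$ and $v\ssm m$. The word $p^{-1}q$ has length $\dist_Q(u,v)$, so it remains to show that it is geodesic.

If it is not, then there are $e\in u\ssm m$ and $e'\in v\ssm m$ with a common label $s$, such that all letters before that of $e$ in $p$, and all letters before that of $e'$ in $q$, are adjacent to $s$. By Lemma~\ref{lem:labels}(a), all parents of $e$ and of $e'$ lie in $m$. Hence $m\cup\{e\}$ and $m\cup\{e'\}$ are vertices. As $e\ne e'$, this contradicts Lemma~\ref{lem:labels}(b).
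\end{proof}

Theorems~\ref{thm:cube} and~\ref{thm:raag} together prove Theorem~\ref{mthm:main}. Isometric embeddings of median graphs preserve medians, so the composition $\Psi\Phi:X\to A_\Gamma$ is a quasimedian quasiisometric embedding.

\section{Products of binary trees} \label{sec:trees}

\begin{proof}[Proof of Theorem~\ref{mthm:binary}]
Rull proved that if a finite graph $\Gamma$ is $n$--colourable, then $A_\Gamma$ quasiisometrically embeds in the product of $n$ free groups of rank two \cite[Thm~1.1]{Rul08}; see also \cite[\S1]{BBP26}. Each of these free groups is quasiisometric to a binary tree. Now compose with the embedding $X\to A_\Gamma$ given by Theorem~\ref{mthm:main}.
\end{proof}

We finish by showing that medians must be lost in this last step. Related obstructions for isometric and stable embeddings of right-angled Artin groups were found by Bader--Bensaid--Petyt \cite{BBP26}. We use the standard hierarchy structure on $\mcg(\Sigma)$, whose coarse median is coarsely equivariant, and two familiar facts about Dehn twists \cite{MM00}. For a fixed multicurve, the group generated by the twists about its components has uniformly bounded projection to every domain other than the annuli about those components. In each of those annuli, the projection coarsely records the exponent of the corresponding twist.

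\begin{proof}[Proof of Theorem~\ref{mthm:no}]
Choose disjoint, non-isotopic essential curves $\alpha$ and $\beta$, and a curve $\gamma$ that crosses both. Let $F=\langle T_\alpha,T_\beta\rangle\cong\mathbf Z^2$, let $F_n=\{T_\alpha^iT_\beta^j:0\le i,j\le n\}$, and let $\tau=T_\gamma$. We claim that there is a constant $C$, independent of $n$ and $k$, such that
\begin{align}
\dist\big(w,\mu(1,T_\alpha^nT_\beta^n,w)\big)\le C &\qquad\text{for all } w\in F_n, \label{eq:box} \\
\dist\big(w,\mu(w\tau^k,w'\tau^k,w)\big)\le C &\qquad\text{for all distinct } w,w'\in F. \label{eq:hair}
\end{align}
By \ref{h:unique}, both can be checked one domain at a time, and \eqref{eq:box} follows directly from the facts above. For \eqref{eq:hair}, we may translate so that $w=1$ and $w'\ne1$. If $Y$ is not the annulus about $\gamma$, then $\dist_Y(1,\tau^k)$ is uniformly bounded, so the median projects uniformly close to $\pi_Y(1)$. If $Y$ is that annulus, then $\dist_Y(1,w')$ is uniformly bounded. So is $\dist_Y(w',w'\tau^k)=\dist_{w'^{-1}Y}(1,\tau^k)$, because $w'$ does not fix $\gamma$. Again the median projects uniformly close to $\pi_Y(1)$.

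Suppose that $(f_1,\dots,f_r)$ is a quasimedian quasiisometric embedding of $\mcg(\Sigma)$ in a product of trees of bounded valence. We may assume that the $f_i$ take values in the vertex sets. By \eqref{eq:box}, the set $f_i(F_n)$ lies in a uniform neighbourhood of a segment of length $O(n)$, so it has $O(n)$ elements. By \eqref{eq:hair}, there is a constant $C'$, independent of $k$, such that
\begin{equation} \label{eq:tree}
\dist\big(f_i(w),\ \mu(f_i(w\tau^k),f_i(w'\tau^k),f_i(w))\big)\le C'
\end{equation}
for all $i$ and all distinct $w,w'\in F$.

Since $\dist(w,w\tau^k)=\dist(1,\tau^k)\to\infty$, we can fix $k$ so large that every $w\in F$ has an index $i=i(w)$ with $\dist(f_i(w),f_i(w\tau^k))>C'$. This distance is also bounded above independently of $w$. As the trees have bounded valence, the pair $\big(i(w),f_{i(w)}(w\tau^k)\big)$ takes only $O(n)$ values as $w$ ranges over $F_n$. But $|F_n|=(n+1)^2$, so for large $n$ there are distinct $w,w'\in F_n$ with $i(w)=i(w')=i$ and $f_i(w\tau^k)=f_i(w'\tau^k)$. The median in \eqref{eq:tree} is then $f_i(w\tau^k)$, which contradicts the choice of $i(w)$.
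\end{proof}

\end{document}
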